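# Uniqueness and freezing of equilibrium states for time-one maps of geodesic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the time-one map of a three-dimensional contact Anosov flow, we prove that every Hölder potential has either a unique equilibrium state or an equilibrium state of zero entropy. When there is none of zero entropy, the horocyclic foliation also has a unique transverse measure with the associated Jacobian. No condition is imposed along the flow direction.

The zero-entropy alternative really occurs. For a dense set of negatively curved metrics, both uniqueness statements fail in every Hölder class of exponent below one. We also answer negatively the question of Carrasco and Rodriguez-Hertz on unipotent flows.

## 1. Results

Let $g_t$ be a mixing Anosov flow on a closed connected manifold $M$, and let $f=g_1$. For a Hölder function $\varphi$ put
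$$P(\varphi)=\sup_\nu\big(h_\nu(f)+\nu(\varphi)\big),\qquad \Lambda(\varphi)=\max_\nu\nu(\varphi),$$
where $\nu$ ranges over the $f$-invariant probabilities. An *equilibrium state* is a measure attaining the first supremum.

For $z,z'$ on the same strong stable leaf put
$$\mathcal D(z,z')=\sum_{j\ge0}\big(\varphi(f^jz')-\varphi(f^jz)\big).$$
A *$\varphi$-transverse measure* is a nonzero family $\mathfrak m$ of Radon measures on weak unstable plaques such that
$$\mathfrak m(HA)=\int_Ae^{\mathcal D(z,Hz)}\,d\mathfrak m(z)$$
for every strong stable holonomy $H$. Up to time reversal, this is the Jacobian studied in [CR1].

### What was known

Suppose that $\varphi=\int_0^1\phi\circ g_t\,dt$ is a *flow average*. Then the equilibrium state is unique, both for the flow [BR] and for $f$ [CPZ, CR2]. The transverse measure is unique by Bowen–Marcus [BM] when $\phi=0$ and by Babillot–Ledrappier [BL] in general. Other proofs are in [S] and in [CR1], our starting point.

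The general theorem of [CPZ] assumes bounded distortion of Birkhoff sums along the center. This forces $\nu(\varphi\circ g_t)=\nu(\varphi)$ for all invariant $\nu$, so $\varphi$ has the same integrals as its flow average. Spectral gap results such as [T] give access to perturbations of the geometric potential.

A general potential does not reduce to the flow. Its Birkhoff sums at nearby points of one flow line can separate linearly, and $f$ has many invariant measures that the flow does not preserve [QS]. For time-one maps of geodesic flows, I know of no earlier uniqueness theorem for general Hölder potentials and no earlier example of non-uniqueness. This account of the literature is from memory.

### What is new

**Theorem A.** *Let $g_t$ be a smooth contact Anosov flow on a closed connected 3-manifold, for instance the geodesic flow of a negatively curved surface. Let $\varphi$ be any Hölder function with $P(\varphi)>\Lambda(\varphi)$. Then:*

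1. *$(f,\varphi)$ has exactly one equilibrium state, and it has full support.*
2. *There is exactly one $\varphi$-transverse measure, up to a scalar.*

The hypothesis says precisely that no equilibrium state has zero entropy. It is $C^0$-open. It holds for all flow averages, and whenever $\max\varphi-\min\varphi<h_{\rm top}(f)$.

For any Hölder $\varphi$, the function $\beta\mapsto P(\beta\varphi)-\beta\Lambda(\varphi)$ on $[0,\infty)$ is continuous, nonnegative, nonincreasing, and positive at $0$. So there is $\beta_c\in(0,\infty]$ such that Theorem A applies for $\beta<\beta_c$, while $P(\beta\varphi)=\beta\Lambda(\varphi)$ for $\beta\ge\beta_c$. Uniqueness can therefore be lost only through this *freezing*. Freezing is impossible for the flow, but it happens for the time-one map.

**Theorem B.** *On any closed connected manifold, a $C^\infty$-dense set of the negatively curved metrics has the following property, where $f$ is the time-one map of the geodesic flow. For each $N\ge1$ there is a union $E$ of $N$ periodic orbits of $f$ such that, for every $0<a<1$,*
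$$h_\nu(f)\le C_{E,a}\int d(z,E)^a\,d\nu(z)\quad\text{for all $f$-invariant }\nu.\tag{1}$$
*Consequently, for large $\beta$, the ergodic equilibrium states of $\varphi=-\beta\,d(\cdot,E)^a$ are exactly the $N$ periodic measures on $E$. Moreover, for large $\beta$, each leaf $W^s(z)$ with $z\in E$ carries its own $\varphi$-transverse measure.*

Question 1 of [CR1] asks whether a differentiable cocycle over a unipotent flow on a compact quotient determines a unique quasi-invariant measure. Uniqueness fails even for the classical, uniquely ergodic, horocycle flow.

**Theorem C.** *There are a closed hyperbolic surface and a real-analytic multiplicative cocycle over its horocycle flow that is the Jacobian of a continuum of mutually singular ergodic probabilities.*

I do not extend Theorem A to higher dimensions, and I do not decide whether Lipschitz potentials can freeze.

**Methods and credit.** For Theorem A we show that positive entropy forces cancellation in the flow direction, before any Gibbs property is known. Obtaining cancellation from the temporal distance is Dolgopyat's idea [D]. The concluding steps follow Marcus's argument as used in [CR1], Lyubich's almost periodic operators, and classical renewal theory. Theorem B uses small-divisor parameter exclusion, and the range $a<1$ is suggested by Kingman's condensation model. Theorem C uses Burger's differential equation for horocycle integrals [Bu].

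Throughout, $c,C$ are positive constants that may change, $e(t)=e^{2\pi it}$, and $\mathbb T=\mathbb R/\mathbb Z$.

## 2. Reduction to a circle extension

### 2.1 Coding

We use the standard Markov coding [B, BR]. It consists of a mixing two-sided subshift of finite type $(\tilde\Sigma,\sigma)$ on $d_0$ letters, a Hölder roof $R>0$, and a Hölder map $\pi:\tilde\Sigma\to M$ with $g_{R(x)}\pi x=\pi\sigma x$. The induced map from the suspension onto $M$ is bounded-to-one. One-letter cylinders map to small rectangles in smooth transverse discs.

Put $F(x,\theta)=(\sigma x,\theta+R(x))$. Fix a smooth compactly supported $\chi\ge0$ of integral one, positive on $[-1,1]$, and set
$$\tilde\varphi(x,\theta)=\sum_{j\in\mathbb Z}\varphi(g_{j-\theta}\pi x)\int_\theta^{\theta+R(x)}\chi(t-j)\,dt.\tag{2}$$
This function is Hölder and $1$-periodic in $\theta$.

The suspension under $R$ of $F$ on $\tilde\Sigma\times\mathbb T$ is a bounded-to-one extension of the flow $(z,\theta)\mapsto(g_tz,\theta+t)$. That flow is isomorphic to the unit suspension of $f$. By Abramov's formula, we obtain a surjection $\tilde\nu\mapsto\nu$ from $F$-invariant to $f$-invariant probabilities with
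$$h_{\tilde\nu}(F)=\tilde\nu(R)\,h_\nu(f),\qquad \tilde\nu(\tilde\varphi)=\tilde\nu(R)\,\nu(\varphi).\tag{3}$$
It sends fully supported measures to fully supported measures.

Since $F$ is isometric on fibres, $h_{\tilde\nu}(F)$ equals the entropy of the projection of $\tilde\nu$ to $\tilde\Sigma$. In particular entropy is upper semicontinuous, so equilibrium states exist.

### 2.2 The contact structure

Until the end of Section 4 we assume the hypotheses of Theorem A.

Let $b$ be a word with first letter $b_-$ and last letter $b_+$. Let $u,u'$ be admissible pasts of $b$, and $v,v'$ admissible futures. With $b$ starting at position $0$, define
$$\Delta=\sum_{k\in\mathbb Z}\big[R\sigma^k(ubv)-R\sigma^k(ubv')-R\sigma^k(u'bv)+R\sigma^k(u'bv')\big].$$
Adding a Hölder coboundary to $R$ does not change $\Delta$.

**Lemma 1.** *There are continuous real functions $\zeta^-$ on pasts and $\zeta^+$ on futures, both at most $D$-to-one for some $D$, and a positive function $J$ on words, such that*
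$$J(bb')\asymp J(b)J(b'),\qquad c\lambda_1^{|b|}\le J(b)\le C\lambda_2^{|b|}\quad(0<\lambda_1\le\lambda_2<1),\tag{4}$$
$$|\Delta|\asymp J(b)\,|\zeta^-(ub_-)-\zeta^-(u'b_-)|\,|\zeta^+(b_+v)-\zeta^+(b_+v')|.\tag{5}$$

*Proof.* The weak foliations are $C^1$ [HK]. They give $C^1$ coordinates $(\zeta^-,\zeta^+)$ on each disc, depending respectively only on $x_{\le0}$ and only on $x_{\ge0}$. Both are bounded-to-one because the coding is.

The four sequences give the corners of a coordinate rectangle. Lift its boundary successively to strong stable and strong unstable leaves. The resulting displacement along the flow is $\pm\Delta$. The contact form $\alpha$ vanishes on these leaves and equals one on the generator of the flow. By Stokes' theorem, $|\Delta|$ is the $|d\alpha|$-area of the rectangle, which is comparable to the product of its side lengths.

Let $J(b)$ be the reciprocal of the unstable expansion along an orbit following $b$. Bounded distortion gives (4), and it turns the area estimate into (5). ∎

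By compactness, for each $k$ there is $\rho_k>0$ such that
$$\text{an interval of length }2\rho_k\text{ meets the }\zeta^\pm\text{-images of at most }D\text{ cylinders of length }k+1.\tag{6}$$

### 2.3 The transfer operator

By Sinai's lemma and averaging, $R$ is cohomologous to a positive Hölder function $r$ depending only on $x_{\ge0}$. Moving $\pi x$ along the flow by the transfer function, we may assume $R=r$.

Let $\Sigma$ be the one-sided shift. For $x\in\Sigma$, let $\bar x$ be its extension by a past chosen to depend only on $x_0$. Sinai's construction also shows that $\tilde\varphi$ is $F$-cohomologous to
$$\psi(x,\theta)=\tilde\varphi(\bar x,\theta)+\sum_{k\ge0}\big[\tilde\varphi F^k(\sigma\bar x,\theta+r(x))-\tilde\varphi F^k(\overline{\sigma x},\theta+r(x))\big].\tag{7}$$
The terms decay exponentially, so $\psi$ is Hölder.

We now let $F$ act on $X=\Sigma\times\mathbb T$ and on $\hat X=\Sigma\times\mathbb R$. Give $\Sigma$ the metric $\lambda^{\min\{i:x_i\ne x_i'\}}$, with $\lambda<1$ chosen so that $r$ is Lipschitz. Use the maximum metric on products, and let $a$ be a Hölder exponent of $\psi$. Write $r_k$ and $S_k\psi$ for Birkhoff sums.

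The inverse branches $(x,\theta)\mapsto(wx,\theta-r_{|w|}(wx))$ are uniformly Lipschitz. Hence, at corresponding $k$-th preimages of two points at distance $\delta<1$,
$$\text{the values of }S_k\psi\text{ differ by at most }Ck\delta^a.\tag{8}$$
Define
$$\mathcal Lu(y)=\sum_{Fy'=y}e^{\psi(y')}u(y'),\qquad Z_k=\|\mathcal L^k1\|_\infty.$$
Preimages of a point are separated, and preimages of a fine net are spanning. So for every continuous potential on $X$, the pressure is the logarithm of the spectral radius of its transfer operator.

Subtract a constant from $\varphi$ so that $P(\varphi)=0$. By (3), $\psi$ has pressure zero, and its integrals against invariant probabilities are uniformly negative. Therefore, for some $\gamma>0$,
$$\min\mathcal L^k1\le1\le Z_k\ \text{ for all }k,\qquad \sup S_k\psi\le-2\gamma k\ \text{ for large }k.\tag{9}$$

## 3. Entropy forces smoothing

### 3.1 Preliminary bounds

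**Lemma 2.** *Let $0<\delta\le1/2$.*

*(a) If $k\ge C\log^2(1/\delta)$, then $F^{-k}y$ is $\delta$-dense in $X$ for every $y\in X$.*

*(b) For $y\in\hat X$, the set $\bigcup_kF^{-k}y$ is $\delta$-dense in some half-space $\Sigma\times(-\infty,\theta_0]$.*

*Proof.* Fix a word $o$ with $oo$ admissible. Since $\zeta^\pm$ are bounded-to-one, we can choose words $u,u'$ of equal length and words $v,v'$ of equal length with the following property. For the pasts $o^\infty u,\ o^\infty u'$, the middle word $o^j$, and the futures $vo^\infty,\ v'o^\infty$, both $\zeta$-differences in (5) are nonzero.

The corresponding numbers $\Delta_j$ satisfy $|\Delta_j|\asymp J(o^j)$. They decay exponentially, and consecutive ones are comparable.

Let $O=o^K$. Inside any longer word, the switch
$$O\,uo^jv\,O\,u'o^jv'\,O\quad\longleftrightarrow\quad O\,uo^jv'\,O\,u'o^jv\,O$$
changes the Birkhoff sum of $r$ by $\pm\Delta_j$, with error at most $C\lambda^K$.

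Fix a large constant $L$. Concatenate $C_1$ switches of each type $j\le C_1\log(1/\delta)$, and take $K$ to be a large multiple of $\log(1/\delta)$. If $C_1$ is large, the greedy algorithm shows that the attainable sums are $\delta$-dense in an interval of length $L$. The concatenation has length at most $C\log^2(1/\delta)$.

Precede it by the first $C\log(1/\delta)$ letters of a target sequence and a connecting word. Follow it by a word connecting to the $\Sigma$-coordinate of $y$. By mixing, this last word can have any sufficiently large length, which proves (a).

Inserting further copies of $o$ moves the interval to infinity in steps smaller than $L$. This proves (b). ∎

For a word $w$ of length $k$, put $\bar\psi(w)=\sup_{[w]\times\mathbb T}S_k\psi$.

**Lemma 3.** *We have $Z_k\le e^{C\log^2(k+2)}$. Also $\sum_{|w|=k}e^{\bar\psi(w)}\le e^{\epsilon_kk}$, where $0\le\epsilon_k\to0$.*

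*Proof.* By (8), $\mathcal L^k1\ge cZ_k$ on a ball of radius $\delta=k^{-1/a}/2$. Lemma 2 then gives
$$\min\mathcal L^{k+j}1\ge ce^{-j\|\psi\|}Z_k$$
for some $j\le C\log^2(k+2)$. The first claim follows from (9).

A $\delta$-net of $X$ has polynomially many points in $k$. So (8) bounds the sum in the second claim by $Ck^CZ_k$. ∎

### 3.2 A finite Markov approximation

For a large integer $n$ put
$$B=n^2,\qquad N=n^6,\qquad m=NB=n^8,\qquad \ell=\lfloor\kappa n\rfloor,\qquad Q=\lceil e^n\rceil,$$
where $\kappa>0$ is small in terms of $\lambda$ and $\lambda_1$. Choose a function $r^*$ of the first $\ell$ letters, with values in $Q^{-1}\mathbb Z$, such that $\|r-r^*\|\le e^{-cn}$.

Fix $y=(x,\theta)$. A *state* is a pair $(b,\vartheta)$, where $b$ is a word of length $\ell$ and $\vartheta\in\theta+Q^{-1}\mathbb Z$ modulo $1$. There are $e^{O(n)}$ states. A transition shifts $b$ by one letter and adds $r^*(b)$ to $\vartheta$. Let $\psi^*(b,\vartheta)$ be the value of $\psi$ at a chosen point of $[b]\times\{\vartheta\}$.

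Words $w$ of length $m$ with $wx$ admissible correspond to paths $s_0,\dots,s_m$ ending at $(x_0\dots x_{\ell-1},\theta)$. Put
$$p(w)=\exp\sum_{i<m}\psi^*(s_i).$$
If $d(y,y')\le e^{-n}$, the weight of the branch $w$ in $\mathcal L^m$ at $y'$ equals
$$p(w)\big(1+O(e^{-cn})\big),\tag{10}$$
because polynomially many exponentially small errors accumulate. In particular $\sum_wp(w)\le2Z_m$.

Let $K(s,s')$ be the total weight of the paths of length $B$ from $s$ to $s'$. The same comparison gives $K(s,s')\le2Z_B$. Normalizing these weights defines a random word $W=w_0\dots w_{B-1}$, which we call the *bridge* from $s$ to $s'$.

**Lemma 4.** *There are $c_0,c>0$ such that the following holds for large $n$. Suppose $K(s,s')\ge e^{-c_0B}$. Insert the bridge in a fixed admissible context and put $\tau(W)=r_m(AWA'x')$, where $|A|\ge B$ and $|AWA'|=m$. Then*
$$|\mathbb E\,e(\xi\tau(W))|\le1-cB^{-2}\qquad\text{for }e^{n/3}\le|\xi|\le e^{3n}.$$

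*Proof.* **Step 1: the bridge branches at most positions.** Fix $\eta\in(0,1/2)$ with $\eta\log d_0<\gamma/2$, and let $k$ be a large constant. Call a law $q$ on $k$-words *concentrated* if some $D$ words carry mass at least $1-\eta$.

Write $\mathrm H$ for Shannon entropy. Lemma 3 gives $\mathrm H(q)+q(\bar\psi)\le\epsilon_kk$ for every $q$. For concentrated $q$, (9) gives the stronger bound
$$\mathrm H(q)+q(\bar\psi)\le\log(2D)+\eta k\log d_0-2\gamma k\le-\gamma k.$$

Let $q_j^+$ be the conditional law of $w_{[j,j+k)}$ given $w_{[0,j)}$. Let $q_i^-$ be the conditional law of $w_{[i-k,i)}$ given $w_{[i,B)}$. By the definition of the bridge,
$$\log K(s,s')=\mathrm H(W)+\mathbb E\sum_{i<B}\psi^*(s_i).$$
For each residue class modulo $k$, the chain rule therefore gives
$$-c_0B\le\sum_{j\text{ in the class}}\mathbb E\big[\mathrm H(q_j^+)+q_j^+(\bar\psi)\big]+O(k).$$
Sum over the classes, and repeat the argument from right to left. If $\mathcal N$ is the number of concentrated laws among all the $q_j^+$ and $q_i^-$, we get
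$$\mathbb E\mathcal N\le\frac2\gamma(\epsilon_k+c_0)B+O(k).\tag{11}$$

**Step 2: two branchings occur at the right distance.** By (5), we can choose $c_1$ so that $J(b)\le c_1/|\xi|$ forces $|\xi\Delta|\le1/2$. For $k\le i\le B/2$, let $j(i)$ be the first $j>i$ with $J(w_{[i,j)})\le c_1/|\xi|$. By (4),
$$J(w_{[i,j(i))})\asymp|\xi|^{-1},\qquad \ell\le j(i)-i\le Cn.$$
The map $i\mapsto j(i)$ is at most $C_2$-to-one, because $j(i)=j(i')$ with $i<i'$ implies $J(w_{[i,i')})\asymp1$. The constant $C_2$ does not depend on $k$ or $c_0$.

Fix $k$ and $c_0$ so that (11) is at most $B/(10C_2)$ for large $n$. With probability at least $1/2$, there is then an $i$ such that neither $q_i^-$ nor $q^+_{j(i)}$ is concentrated. Hence, for some deterministic pair $(i,j)$, the event
$$\mathcal E=\{j(i)=j,\text{ and neither }q_i^-\text{ nor }q_j^+\text{ is concentrated}\}$$
has probability at least $1/(2B^2)$.

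**Step 3: cancellation.** Let $\mathcal G$ be the $\sigma$-algebra generated by $w_{[i,j)}$ and the phase of $s_i$. Since $j-i\ge\ell$, it is also generated by $s_i,\dots,s_{j-\ell}$. By the Markov property, $U=w_{[0,i)}$ and $V=w_{[j,B)}$ are independent given $\mathcal G$.

The endpoints $s,s'$ are fixed, so each of $w_{[0,j)}$ and $w_{[i,B)}$ determines the phase of $s_i$. Thus $q_i^-$ and $q_j^+$ are also the conditional laws given $\mathcal G$. In particular $\mathcal E\in\mathcal G$.

Condition on an atom of $\mathcal G$ inside $\mathcal E$, and take independent copies $U',V'$. Extend $A$ to an infinite past. Then
$$\tau(U,V)-\tau(U,V')-\tau(U',V)+\tau(U',V')=\Delta+O(\lambda^B).$$
We always have $|\xi\Delta|\le1/2$. By (6) and non-concentration, both $\zeta$-differences in (5) exceed $\rho_k$ with probability at least $\eta^2$. In that case $|\xi\Delta|\ge c$.

Two applications of Cauchy–Schwarz now give, on $\mathcal E$,
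$$|\mathbb E[e(\xi\tau)\mid\mathcal G]|^4\le\mathbb E[\cos2\pi\xi\Delta\mid\mathcal G]+O(e^{3n}\lambda^B)\le1-c.$$
Off $\mathcal E$ we use the trivial bound $1$. Averaging over $\mathcal G$ proves the lemma. ∎

**Lemma 5.** *Let $G(w)$ depend only on the first $B$ letters of $w$, with $|G|\le1$. If $d(x,x')\le e^{-n}$ and $e^{n/3}\le|\xi|\le e^{3n}$, then*
$$\Big|\sum_wp(w)G(w)\,e(\xi r_m(wx'))\Big|\le e^{-cn^2}.$$

*Proof.* Group the paths according to $(s_0,s_B,\dots,s_m)$. There are $e^{O(nN)}=e^{o(m)}$ groups. Within each group, the $N$ blocks are independent bridges.

Call a block *heavy* if its weight $K$ is at least $e^{-c_0B}$. Every block has $K\le2Z_B=e^{o(B)}$. So the groups with fewer than $N/2$ heavy blocks have total weight at most $e^{-c_0m/2+o(m)}$.

In any other group, select at least $N/5$ pairwise nonadjacent heavy blocks, excluding the first block. Condition on all unselected blocks. This fixes $G$.

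The selected blocks $W_l$ are separated by at least $B$ fixed letters. Changing them one at a time from a reference configuration gives
$$r_m(wx')=\text{const}+\sum_l\tau_l(W_l)+O(N\lambda^B),$$
where each $\tau_l$ has the form required in Lemma 4. By independence, the conditional expectation of $e(\xi r_m)$ has modulus at most
$$(1-cB^{-2})^{N/5}+Ce^{3n}N\lambda^B\le e^{-cn^2}.$$
The total weight is at most $2Z_m\le e^{C\log^2n}$, which is absorbed by decreasing $c$. ∎

### 3.3 Equicontinuity

Let $\omega(u,\delta)$ denote the modulus of continuity of a function $u$ on $\hat X$.

**Proposition 6.** *For large $n$ and every bounded continuous $u$ on $\hat X$,*
$$\omega(\mathcal L^mu,e^{-n})\le e^{-cn}\|u\|+CZ_m\,\omega(u,e^{-2n}).$$

*Proof.* Let $y=(x,\theta)$ and $y'=(x',\theta')$ be $e^{-n}$-close. By (10) and Lemma 3, we may use the weights $p(w)$ at both points, at a cost of $e^{-cn}\|u\|$. The phases of all their preimages lie in an interval $I$ of length $O(m)$.

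For each $B$-word $b$ choose $x_b\in[b]$. Restrict $u(x_b,\cdot)$ to the $1$-neighbourhood of $I$, and convolve it with the Fejér kernel of bandwidth $e^{3n}$. On $[b]\times I$ this gives
$$u(\cdot,t)=\int_{|\xi|\le e^{3n}}G_\xi(b)\,e(\xi t)\,d\xi+O\big(\omega(u,e^{-2n})+e^{-n}\|u\|\big),$$
with $|G_\xi|\le Cm\|u\|$.

By Lemma 5, the frequencies $|\xi|\ge e^{n/3}$ contribute at most $Cme^{3n-cn^2}\|u\|$ at either point.

The phases $\theta-r_m(wx)$ and $\theta'-r_m(wx')$ differ by $O(e^{-n})$. So the remaining frequencies contribute at most $CmZ_me^{-n/3}\|u\|$ to $\mathcal L^mu(y)-\mathcal L^mu(y')$. Lemma 3 completes the proof. ∎

**Corollary 7.** *Let $u$ be bounded and Lipschitz. Let $u_t$ denote either the sequence $\mathcal L^tu$ or the sequence $\sum_{k<t}\mathcal L^ku$. Then, for all $t$ and all large $n$,*
$$\omega(u_t,e^{-n})\le C_u\Big(1+\max_{s\le t}\|u_s\|\Big)e^{-cn}.$$

*Proof.* By (8), $\omega(\mathcal L^ku,\delta)\le C_u(k+1)Z_k\delta^a$. This gives the desired estimate for $u_s$ when $s\le m$. For $s>m$ we have $u_s=\mathcal L^mu_{s-m}$ for the first sequence, and $u_s=\mathcal L^mu_{s-m}+u_m$ for the second.

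Fix $t$ and put $\Omega(n)=\max_{s\le t}\omega(u_s,e^{-n})$. Proposition 6 and Lemma 3 give
$$\Omega(n)\le C_u\Big(1+\max_{s\le t}\|u_s\|\Big)e^{-cn}+e^{C\log^2n}\,\Omega(2n).$$
Iterate this inequality. After $j$ steps the accumulated factor is at most $\exp(Cj\log^2(2^jn))$. The remainder tends to zero, since $\Omega(2^jn)\le C_{u,t}e^{-a2^jn}$. The resulting series has the stated bound, with a smaller $c$. ∎

## 4. Proof of Theorem A

### 4.1 The equilibrium state

We first show that $Z_t$ is bounded. Suppose $Z_t=\max_{s\le t}Z_s$. By Corollary 7, $\mathcal L^t1\ge Z_t/2$ on a ball whose radius is independent of $t$. Lemma 2(a) gives $\min\mathcal L^{t+j}1\ge cZ_t$ for a fixed $j$. Then (9) gives $Z_t\le1/c$.

It follows that $\{\mathcal L^tu\}$ is bounded and equicontinuous for Lipschitz $u$ on $X$. By density, the same holds for all $u\in C(X)$. Since $Z_t\ge1$, the ball argument now gives $\mathcal L^{t+j}1\ge c$ for all $t$, with new constants $j$ and $c$. A limit of Cesàro averages of $\mathcal L^t1$ is therefore a continuous function $\varrho>0$ with $\mathcal L\varrho=\varrho$.

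Define the Markov operator $\mathcal Pu=\mathcal L(\varrho u)/\varrho$. For real $u\in C(X)$, the numbers $\min\mathcal P^tu$ increase to a limit $\mu(u)$. Any uniform limit point $v$ of $\mathcal P^tu$ satisfies $\min\mathcal P^jv=\mu(u)$ for every $j\ge0$. So for each $j$, the function $v$ equals $\mu(u)$ on some entire fibre $F^{-j}y_j$. Lemma 2(a) forces $v$ to be constant. Hence
$$\mathcal P^tu\to\mu(u)\quad\text{uniformly}.$$
Thus $\mu$ is the only $\mathcal P$-stationary probability. By Lemma 2(a), it has full support.

Let $\nu$ be an equilibrium state of $(F,\psi)$. For real $u\in C(X)$ and $t\in\mathbb R$, the transfer operator of
$$\psi+\log\varrho-\log\varrho\circ F+tu-(\log\mathcal Pe^{tu})\circ F$$
fixes the function $1$. This potential therefore has pressure zero, and so
$$t\,\nu(u)-\nu(\log\mathcal Pe^{tu})\le0\quad\text{for all }t.$$
Equality holds at $t=0$. Differentiating there gives $\nu(u)=\nu(\mathcal Pu)$, so $\nu=\mu$. Part 1 now follows from (3).

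### 4.2 Stationary Radon measures on $\hat X$

We show that $\mathcal P$ has at most one stationary Radon measure on $\hat X$, up to a scalar. Its Markov chain decreases $\theta$ at each step by an amount between $\min r$ and $r_+=\max r$.

Let $\varrho u$ be Lipschitz with compact support, and put $v=\sum_{k\ge0}\mathcal P^ku$. The chain visits the support of $u$ a bounded number of times, so the partial sums are uniformly bounded. By Corollary 7, $v$ is uniformly continuous. Above the support of $u$ it satisfies $v=\mathcal Pv$.

Stop the chain when it enters the strip $\Sigma\times[t,t+r_+]$. This shows that, for large $t$, all values of $v$ above the strip lie between its minimum and maximum on the strip. These extrema therefore converge monotonically, as $t\to\infty$, to limits $v_-\le v_+$.

Take a locally uniform limit $w$ of the translates $v(x,\theta+k)$ along integers $k\to\infty$. Then $w=\mathcal Pw$ and $v_-\le w\le v_+$, and both bounds are attained. A maximum or minimum of $w$ propagates to all preimages. Lemma 2(b) and uniform continuity give $v_-=v_+$. So $v$ tends uniformly to a constant $I(u)$ as $\theta\to+\infty$.

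Now let $\mathfrak n$ be a stationary Radon measure, and put $Y_t=\{\theta<t\le\theta+r(x)\}$. Stationarity gives
$$\mathfrak n\{t\le\theta+r<t'\}=\mathfrak n\{t\le\theta<t'\},$$
so $\mathfrak n(Y_t)$ does not depend on $t$. For large $t$,
$$\mathcal P(v1_{\{\theta+r<t\}})=v1_{\{\theta<t\}}-u.$$
These functions have compact support, because $v$ vanishes below the support of $u$. Integrating gives $\mathfrak n(u)=\int_{Y_t}v\,d\mathfrak n$. Letting $t\to\infty$, we obtain
$$\mathfrak n(u)=\mathfrak n(Y_0)\,I(u).$$
This proves the claim.

### 4.3 The transverse measure

*Uniqueness.* Define $\iota:\hat X\to M$ by $\iota(x,\theta)=g_{-\theta}\pi\bar x$. Locally it is a bounded-to-one map into a weak unstable plaque. Locally, too, $\iota F=H\iota$ for a strong stable holonomy $H$. From (2) and (7),
$$\mathcal D(\iota y,\iota Fy)=-\psi(y)+\Theta(Fy)-\Theta(y),$$
where $\Theta$ is the continuous function given by the locally finite sum
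$$\Theta(x,\theta)=\sum_j\varphi(g_j\iota(x,\theta))\Big(1_{\{j\ge0\}}-\int_{\theta-j}^\infty\chi\Big).$$

Given a $\varphi$-transverse measure $\mathfrak m$, pull it back locally with multiplicity:
$$\iota^*\mathfrak m(A)=\int\#(A\cap\iota^{-1}z)\,d\mathfrak m(z).$$
The Radon measure $\hat{\mathfrak m}=e^{-\Theta}\iota^*\mathfrak m$ satisfies $\hat{\mathfrak m}(FA)=\int_Ae^{-\psi}\,d\hat{\mathfrak m}$ whenever $F|_A$ is injective. So $\varrho\hat{\mathfrak m}$ is $\mathcal P$-stationary, and by §4.2 it is determined up to a scalar. Every strong stable leaf meets the image of $\iota$, so this determines $\mathfrak m$ up to a scalar.

*Existence.* Fix $z_0$, and let $d_s$ be distance along the line $W^s(z_0)$. Exponential contraction gives $|\mathcal D(z_0,z)|\le C\log(2+d_s(z_0,z))$.

Give each intersection point $z$ of this leaf with a transversal the weight
$$\exp\big(\mathcal D(z_0,z)-\epsilon\,d_s(z_0,z)\big),$$
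divided by the integral of this function over the leaf. These measures are locally bounded uniformly in $\epsilon$, and their mass on a fixed finite family of compact plaques is bounded below. They obey the required rule for each holonomy up to a factor $e^{O(\epsilon)}$. Any weak limit as $\epsilon\to0$ is a $\varphi$-transverse measure. ∎

## 5. Proof of Theorem B

An orbit can gain entropy at little cost only by waiting near $E$ for long, variable times. This requires the excursions between the waits to have nearly integer durations. We show that, for almost every metric in a suitable family, there are too few such excursions.

### 5.1 A family of metrics

Start with any negatively curved metric $\mathsf g$ and a Markov coding of its geodesic flow. Choose a closed orbit $\mathcal O$ avoiding the Markov boundaries, so that it has a unique coding. Such orbits exist: closed orbits are dense, while the stable and unstable boundaries are closed, nowhere dense, and respectively forward and backward invariant.

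After passing to a higher block coding, $\mathcal O$ is coded by $p^\infty$, where the word $p$ has distinct letters. Rescale $\mathsf g$ slightly so that $\mathcal O$ has rational length $k_0/q_0$, in lowest terms.

Choose a smooth $\rho\ge0$ vanishing exactly on the underlying closed geodesic. Set $\mathsf g_t=e^{2t\rho}\mathsf g$ for $t\in[0,t_0]$, with $t_0$ small. The orbit $\mathcal O$ and its length persist. Structural stability [KKPW] transports the coding to these flows, continuously in $t$ and with uniform Hölder bounds.

Fix $N$ and $a$. It suffices to prove the conclusions for almost every $t$, since we may then intersect over all $N$ and all rational $a$.

Let $T=1/(Nq_0)$, and let $E$ be the $g_T$-orbit of $\pi(p^\infty)$. It has $Nk_0$ points and splits into exactly $N$ orbits of $g_1$. Put $V=d(\cdot,E)^a$.

We have $V\circ g_T\le CV$. So inequality (1) for $g_T$ implies it for $g_1$, by averaging a measure over the powers of $g_T$. Likewise $\sum_{j\ge0}V\circ g_{jT}\le C\sum_{j\ge0}V\circ g_j$. We may therefore rescale time and assume that $T=1$ and that the period $\ell_0$ of $\mathcal O$ is an integer. Write $\|\cdot\|$ for distance to $\mathbb Z$.

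Call a maximal run $p^m$ a *wait*, and the word between two consecutive waits an *excursion*. A *string* is an alternation
$$w=\gamma_1p^{m_1}\gamma_2\cdots p^{m_{k-1}}\gamma_k$$
of excursions and waits. Define
$$\tau_t(w)=\lim_{m\to\infty}\big[\text{period of the orbit coded by }(wp^m)^\infty\text{ for }\mathsf g_t\ -\ m\ell_0\big].$$
The limit exists because the roof is Hölder. We claim that, for $t<t'$,
$$c(t'-t)\le\tau_{t'}(w)-\tau_t(w)\le C(t'-t)\sum_i|\gamma_i|.\tag{12}$$

By the first variation formula, the derivative of a period is the integral of $\rho$ along the orbit. Each wait contributes a bounded amount, by exponential closeness to $\mathcal O$. This gives the upper bound.

At an excursion letter, the window of radius $|p|$ is not a subword of $p^\infty$. By compactness and unique coding,
$$\text{at every excursion letter, the orbit is at distance at least }c\text{ from }\mathcal O.\tag{13}$$
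So for large $m$, the closed orbit passes through a vector at a fixed small distance from $\mathcal O$. Take this distance smaller than the distance from $\mathcal O$ to its reverse. The unit geodesic arc starting at such a vector is not contained in $\{\rho=0\}$. Compactness gives the lower bound in (12).

### 5.2 Parameter exclusion

Choose constants $1<b<1/a$, $\ 1/b<s<1$ and $1<\kappa<bs$. For large $A$ put
$$A_n=A^{\kappa^{n-1}},\qquad\varepsilon_n=A_n^{-b}.$$
Then $A_{n+1}\varepsilon_n^s=A_n^{\kappa-bs}\le1/2$, and these numbers are summable.

From now on, each wait in a string is marked either *charged* or *free*. A free wait must have $m\ge A_1$, and it has *level* $n$ if $A_n\le m<A_{n+1}$. The *cost* of a marked string is
$$[w]=\sum_i|\gamma_i|+\sum_{\text{charged}}m_i^{1-ab}.$$
Choose $\beta_1$ so large that the sum of $e^{-\beta_1[w]}$ over all alternations of nonempty words and charged waits is at most $\varepsilon_1^s$. Set $\beta_{n+1}=\beta_n+n^{-2}$ and $\beta_*=\lim\beta_n$.

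Let $\mathcal W_n(t,\eta)$ be the set of marked strings satisfying two conditions:

- All free waits have level less than $n$.
- For each $1\le j\le n$, every piece $w'$ obtained by cutting at the free waits of level at least $j$ satisfies $\|\tau_t(w')\|\le\varepsilon_j+\eta$.

Let $\mathcal V_n(t)$ consist of the concatenations of one or more elements of $\mathcal W_n(t,\varepsilon_n)$, separated by free waits of level $n$.

**Lemma 8.** *Outside a set of parameters whose measure tends to $0$ as $A\to\infty$,*
$$\sum_{w\in\mathcal V_n(t)}e^{-\beta_n[w]}\le2\varepsilon_n^s\quad\text{for all }n.\tag{14}$$

*Proof.* Put
$$R_n(t)=\sum_{w\in\mathcal W_n(t,\varepsilon_n)}e^{-\beta_n[w]},\qquad G_n=\{t:R_j(t)\le\varepsilon_j^s\text{ for all }j\le n\}.$$
Then $G_1=[0,t_0]$. For $t\in G_n$, the sum in (14) is at most $R_n/(1-A_{n+1}R_n)\le2\varepsilon_n^s$. It remains to estimate the measure of $G_n\setminus G_{n+1}$.

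Let $L_n=n^2\log(1/\varepsilon_{n+1})$. Every string counted in $R_{n+1}(t)$ belongs to $\mathcal V_n(t)$. So for $t\in G_n$, the strings of cost above $L_n$ contribute at most
$$2\varepsilon_n^se^{-L_n/n^2}=2\varepsilon_n^s\varepsilon_{n+1}\le\varepsilon_{n+1}^s/2.$$

Divide $[0,t_0]$ into $O(L_n/\varepsilon_n)$ intervals so short that, by (12), $\tau_t(w)$ varies by at most $\varepsilon_n/2$ on each of them whenever $[w]\le L_n$. In each interval $I$ meeting $G_n$, choose $t_I\in I\cap G_n$.

Let $t\in I$, and let $w\in\mathcal W_{n+1}(t,\varepsilon_{n+1})$ have cost at most $L_n$. Since $\varepsilon_{n+1}+\varepsilon_n/2\le\varepsilon_n$, the string $w$ lies in the fixed set $\mathcal V_n(t_I)$. It also satisfies $\|\tau_t(w)\|\le2\varepsilon_{n+1}$. For each fixed $w$, the lower bound in (12) confines this last condition to a subset of $I$ of measure at most $C\varepsilon_{n+1}$.

The contribution of these strings to $R_{n+1}$ therefore has integral at most $C\varepsilon_n^s\varepsilon_{n+1}$ over $I$. Markov's inequality, summed over the intervals, gives
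$$|G_n\setminus G_{n+1}|\le CL_n(\varepsilon_{n+1}/\varepsilon_n)^{1-s}.$$
The sum of these bounds over $n$ tends to zero as $A\to\infty$. ∎

Almost every $t$ therefore satisfies (14) for arbitrarily large values of $A$. Fix such a $t$ and a large such $A$.

### 5.3 Marking actual orbits

Along an orbit of $F$, define the *phase* $\theta^*$ of a wait to be the value of $\theta$ at the start of its middle copy of $p$. Mark the wait free if $m\ge A_1$ and $\|\theta^*\|\le m^{-b}/3$. Otherwise mark it charged. We need two facts.

**(i) The cost of a string is at most $C$ times the sum of $\tilde V$ along it.** Here $\tilde V$ is defined by (2).

By (13), each excursion letter contributes at least $c$. This also pays for the charged waits with $m<A_1$.

In any other charged wait, $\|\theta^*\|>m^{-b}/3$. Because $\ell_0$ is an integer, each copy of $p$ in the middle third starts at phase $\theta^*+O(e^{-cm})$ modulo one, and at a base point $O(e^{-cm})$-close to $p^\infty$. Each such copy contributes at least $c\|\theta^*\|^a$. The wait therefore contributes at least $cm^{1-ab}$.

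**(ii) A string lying between two free waits of level at least $n$, whose own free waits have level at most $n$, belongs to $\mathcal V_n(t)$.**

For any string $w'$ between waits of lengths $m,m'$, Hölder continuity of the roof shows that their phases differ by $\tau_t(w')+O(e^{-c\min(m,m')})$ modulo one. If both waits are free of level at least $j$, then
$$\|\tau_t(w')\|\le\tfrac23A_j^{-b}+Ce^{-cA_j}\le\varepsilon_j.$$
These are all the required conditions.

### 5.4 The entropy inequality

Consider the marked strings of at most $L$ letters that occur along orbits. They involve $O(\log\log L)$ levels. Call a free wait a *left record* if its level exceeds all earlier levels in the string, and define *right records* symmetrically. Cut the string at all its records.

There are $O(\log\log L)$ cuts, and each has at most $L$ possible lengths. By (ii), a piece between consecutive cuts lies in $\mathcal V_j(t)$, where $j$ is the smaller of their two levels. The end pieces have only charged waits. By (14) and the choice of $\beta_1$, the possibilities for each piece have total weight at most one. Thus
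$$\sum_we^{-\beta_*[w]}\le L^{O(\log\log L)}=e^{o(L)}.\tag{15}$$

Let $\tilde\nu$ be ergodic for $F$. If it projects to the orbit of $p^\infty$, its entropy is zero. If the word $p$ has probability zero, then $\tilde\nu(\tilde V)\ge c$ by (13), while the entropy is at most $\log d_0$.

In the remaining case, the ergodic theorem shows that the first $L$ letters of a typical point form a string, apart from $o(L)$ letters at the ends. By (i), its cost is at most $CL\,\tilde\nu(\tilde V)+o(L)$. By (15), a set of measure at least $1/2$ is then covered by
$$\exp\big(\beta_*CL\,\tilde\nu(\tilde V)+o(L)\big)$$
cylinders of length $L$. The Shannon–McMillan–Breiman theorem bounds the entropy by $\beta_*C\,\tilde\nu(\tilde V)$.

So $h_{\tilde\nu}(F)\le C\tilde\nu(\tilde V)$ in all cases. Ergodic decomposition and (3) prove (1).

### 5.5 Transverse measures on single leaves

Let $z\in E$. Write $z'\in W^s(z)$ as $g_u\pi x$ with $0\le u<R(x)$. By unique coding of $\mathcal O$, the future of $x$ ends in $p^\infty$. Along the $F$-orbit of $(x,-u)$, the phases in this final wait tend to $0$ modulo one. We regard it as a free wait of infinite level.

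Mark the preceding part of the future as in §5.3. Its initial excursion or wait may be truncated, which changes the estimates only by constants. By (i), its cost is at most $C+C\sum_{j\ge0}V(g_jz')$.

Cut at left records only. There is at most one of each level. By (ii) and (14), the total $e^{-\beta_*[\cdot]}$-weight of all these marked futures is at most
$$C\prod_{n\ge1}\big(1+2A_{n+1}\varepsilon_n^s\big)<\infty.$$

The points of $W^s(z)$ with a given future lie in boundedly many local strong stable leaves. Hence, for large $\beta$,
$$\int_{W^s(z)}\exp\Big(-\beta\sum_{j\ge0}V(g_jz')\Big)\,dz'<\infty.$$
By the comparison of sums in §5.1, this also holds for the original time-one map.

For $\varphi=-\beta V$, the integrand is $e^{\mathcal D(z,z')}$. Giving this mass to each intersection point $z'$ of $W^s(z)$ with a transversal therefore defines a locally finite measure. It is a $\varphi$-transverse measure by the cocycle identity for $\mathcal D$. ∎

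## 6. Proof of Theorem C

Let $S_+$ be a hyperbolic one-holed torus with geodesic boundary of length $\ell$, degenerating to a fixed punctured torus as $\ell\to0$. Let $S$ be its double.

Take the positive first Dirichlet eigenfunction $\phi$ of $S_+$, with maximum $1$, and extend it oddly to $S$. It is real-analytic and satisfies $\Delta\phi=-\lambda\phi$, where $\Delta$ is now the Laplacian. Lift it to the upper half-plane so that the short geodesic is the imaginary axis, with $S_+$ immediately to its right. Then $\phi(e^\ell z)=\phi(z)$.

**The limit of $\phi$.** Put $\vartheta=\pi/2-\arg z$, a harmonic function. Consider the embedded half-collar $0\le\vartheta\le\vartheta_0$, where $\cos\vartheta_0=\ell$. Its complement in $S_+$ has bounded diameter. The test function equal to $\vartheta/\vartheta_0$ on the collar and to $1$ elsewhere gives $\lambda=O(\ell)$.

On the collar, $\phi$ is superharmonic. Since $\Delta\log\cos\vartheta=-1$, the function $\phi-\lambda\log(\cos\vartheta/\ell)$ is subharmonic. The two functions differ by at most $\lambda\log(1/\ell)=o(1)$.

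By the maximum principle, $\phi$ reaches $1-o(1)$ off the collar. Limits of lifts centred at such points are harmonic and attain their maximum $1$. So $\phi\to1$ uniformly off the collar in $S_+$.

Comparison with $\vartheta/\vartheta_0$ on the collar, oddness, and elliptic estimates now give
$$\phi(x+iy)\longrightarrow\tfrac2\pi\arctan(x/y)\quad\text{in }C^1_{\rm loc},\qquad |\phi_x|\le C/y.\tag{16}$$

**Horocycle integrals.** Write $\lambda=\epsilon(1-\epsilon)$ with $\epsilon$ small. For $1\le|t|\le2$ set
$$I_t(y)=\int_0^t\phi(x+iy)\,dx,\qquad Q_t(y)=(1-\epsilon)y^{-\epsilon}I_t-y^{1-\epsilon}I_t'.$$
The eigenvalue equation gives $y^2I_t''+\lambda I_t=-y^2[\phi_x]_0^t=O(y)$. Therefore $Q_t'=O(y^{-\epsilon})$, uniformly in $t$ and $\ell$.

For the limit function in (16), $I_t\to|t|$ and $yI_t'\to0$ as $y\to0$. So we can fix a small $y_0$, and then a small $\ell$, such that $Q_t\ge1/2$ on $(0,y_0]$.

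Since $(y^{\epsilon-1}I_t)'=-y^{2\epsilon-2}Q_t$, integration gives $I_t(y)\ge cy^\epsilon$ for all small $y$. Dilation invariance then yields, for each fixed $y$ and all large $|t|$, of either sign,
$$\int_0^t\phi(x+iy)\,dx\ge c\,y^\epsilon|t|^{1-\epsilon}.\tag{17}$$

**The measures.** Let $h_t$ be the horocycle flow on $T^1S$. Regard $\phi$ as a function on $T^1S$, and define the real-analytic cocycle
$$\alpha(z,t)=\exp\Big(-\int_0^t\phi(h_sz)\,ds\Big).$$
Let $z_y$ be the upward unit vector at $iy$, whose horocycle is horizontal. By (17), the measure $\alpha(z_y,t)\,dt$ on $\mathbb R$ is finite. Its normalized image $\mathfrak m_y$ under $t\mapsto h_tz_y$ is ergodic, being carried by one orbit. The cocycle identity gives
$$\mathfrak m_y(h_tA)=\int_A\alpha(z,t)\,d\mathfrak m_y(z).$$

The stabilizer of $\infty$ in the surface group is generated by $z\mapsto e^\ell z$. So the orbits of $z_y$ for $1\le y<e^\ell$ are distinct, and the measures $\mathfrak m_y$ are mutually singular. ∎
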